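# Sparse Linear Regression with Arbitrary Regressors under Relative Perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that sparse linear regression becomes tractable for every design matrix once each entry is multiplied by an independent random factor. Suppose $s$ of the $N$ coefficients are nonzero and each takes one of $K$ values. For smooth factors within $\sigma$ of one, a polynomial-time algorithm makes $O(\sigma^{-2}s\log(eNK/s))$ prediction mistakes in expectation, and for random signs the factor $\sigma^{-2}$ disappears. The unperturbed regressors may be collinear, unbounded, mostly zero, or chosen adaptively. The bound is optimal for fixed $\sigma$, and it yields stable recovery of real coefficients with a sample size that is logarithmic in the dynamic range of the design.

## 1 Introduction

Regressors in large data sets seldom share a common scale. Firm sizes and city populations follow power laws (Gabaix, 2009). Word counts are mostly zero and occasionally very large (Gentzkow *et al.*, 2019). Such regressors can also be nearly collinear. Standard guarantees for sparse regression exclude these features through a restricted eigenvalue condition (Bickel *et al.*, 2009). Some condition is needed, because the problem is computationally hard for worst-case designs (Natarajan, 1995; Zhang *et al.*, 2014; Gupte *et al.*, 2024).

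This paper asks whether a little randomness in each entry, proportional to the size of that entry, is enough. The model is

$$
y_t=x_t'\beta_0+e_t,\qquad x_{ti}=b_{ti}\,\xi_{ti},\qquad t=1,\dots,T,\quad i=1,\dots,N, \tag{1}
$$

where $\beta_0$ has at most $s$ nonzero entries, the $b_{ti}$ are arbitrary and unobserved, and the multipliers $\xi_{ti}$ are independent. The leading case is the *relative perturbation* $\xi_{ti}=1+\sigma\zeta_{ti}$ with $|\zeta_{ti}|\le1$. It preserves the zeros, signs and orders of magnitude of the design. A second case is $\xi_{ti}=\pm1$, which covers every matrix with independent symmetric entries.

The answer is yes. For fixed $\sigma$, our algorithm has the optimal mistake bound, whatever the $b_{ti}$ are. If the entries within each row differ in magnitude by a factor of at most $\varrho$, it recovers a real vector $\beta_0\in[-1,1]^N$ to accuracy $\varepsilon$ from

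$$
T=O\Big(\sigma^{-2}\,s\log\frac{eN\varrho}{\sigma\varepsilon}\Big)
$$

observations. For integer coefficients, $\varrho$ does not enter at all.

The algorithm keeps a probability distribution for each coefficient. For each observation it selects a scale from these distributions and clips all candidate contributions at that scale, so that large contributions enter only through their signs. It then multiplies each weight by a quadratic function of the clipped contribution. The linear term makes progress when none of the true contributions is clipped. When some are clipped, the linear term can point in the wrong direction. In that case the random multipliers tend to make the residual large, and the quadratic term more than covers the loss.

The closest work is the smoothed analysis of $\ell_1$ methods. Sivakumar *et al.* (2020) and Liu *et al.* (2020) add Gaussian noise to bounded adversarial regressors and verify a restricted eigenvalue condition. Aigner-Horev *et al.* (2025) prove the robust null space property for additively perturbed matrices, subject to bounds on the unperturbed matrix. Arguments of this kind compare the smallest perturbation with the largest entry. In model (1) they lose a power of $\varrho$, and they do not cover designs with zeros. Spielman and Teng (2004) proposed relative perturbations as a more faithful model and left their analysis open for linear programming. For sparse regression, we know of no earlier polynomial-time guarantee in this model that holds for all designs.

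Even random signs are beyond basis pursuit. Lecué and Mendelson (2017) construct i.i.d. entries for which $\ell_0$ minimization succeeds with $O(s\log(eN/s))$ observations, while basis pursuit needs a power of $N$ already for $s=1$. Normalizing the columns does not remove the difficulty (Mendelson, 2018). Our results close this gap, for a fixed coefficient vector of given precision, for all sign-symmetric designs.

Other routes around the restricted eigenvalue condition use preconditioning (Kelner *et al.*, 2021), partial rotations (Buhai, 2025), or a random support (Chandrasekaran *et al.*, 2025). Here the support and the coefficients are arbitrary. In online regression, Gerchinovitz (2013) obtains sparsity bounds for arbitrary sequences without a polynomial running time, and Kempka *et al.* (2019) obtain efficient algorithms that are invariant to the scale of each column. Our algorithm combines several known tools: multiplicative updates (Littlestone, 1988), their second-order analysis (Cesa-Bianchi *et al.*, 2007), weighted medians (Horstein, 1963), the clipping function of Huber (1964), and forecasts that balance opposing bets (Vovk *et al.*, 2005).

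Section 2 constructs the clipping device. Section 3 defines the update. Section 4 shows that a potential function decreases in expectation, and Section 5 derives the main theorems from this. Section 6 gives examples and Section 7 concludes. The more technical proofs are in the Appendix.

### Notation

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_\infty$ for the maximum norm, and $\circ$ for the entrywise product. The symbols $\wedge$ and $\vee$ stand for minimum and maximum, and $\phi(u)=(-1)\vee(u\wedge1)$. The letters $c$ and $C$ denote positive absolute constants whose values can change from line to line. No attempt is made to optimize constants.

## 2 A Clipping Device

All period-$t$ quantities are adapted to a filtration $(\mathcal F_t)$. The index $i=0$ is reserved for a gross error in the response.

**Assumption 1.** *The numbers $b_{t0},\dots,b_{tN}$ are $\mathcal F_{t-1}$-measurable. Given $\mathcal F_{t-1}$, the multipliers $\xi_{t0},\dots,\xi_{tN}$ are independent and $1\le|\xi_{ti}|\le2$. For a known $\sigma\in(0,1]$, one of the following holds for all their conditional laws:*

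*a) they have mean zero, in which case we set $\sigma=1$;*

*b) they have densities on $\mathbb R$ with Lipschitz constant $\sigma^{-2}$;*

*c) they have densities bounded by $\sigma^{-1}$.*

A density as in b) that attains the value $p$ has mass at least $p^2\sigma^2$. Hence b) implies c).

**Assumption 2.** *a) $\beta_0\in Q^N$ has at most $s$ nonzero entries, where $1\le s\le N$ and $Q\ni0$ is a known set of $K\ge2$ real numbers.*

*b) $e_t=z_t+b_{t0}\xi_{t0}$ with $|z_t|\le\nu_t$. The tolerance $\nu_t$ is revealed together with $x_t$, and $\bar\nu_t\le\nu_t\le2\bar\nu_t$ for some $\mathcal F_{t-1}$-measurable $\bar\nu_t>0$.*

The small error $z_t$ may depend on current and past regressors in any way. Real coefficients will be handled by absorbing a rounding error into $z_t$. Gross errors may have any size, and $k_T=\#\{t\le T:b_{t0}\ne0\}$ counts them.

The tuning parameters are

$$
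\theta=\begin{cases}c_0\sigma^2&\text{under a) or b)},\\[2pt] c_0\big(\sigma^2\wedge\frac{\sigma}{\log(eN)}\big)&\text{under c)},\end{cases}
\qquad \gamma=2^{-13}\sigma\sqrt\theta,\qquad \eta=2^{-31}.
$$

Here $c_0\le2^{-36}$ is an absolute constant, fixed in the proof of Lemma 5. In particular,

$$
\sqrt\theta\le2^{-18},\qquad 32\theta\le\gamma\le\sigma^2. \tag{2}
$$

Fix a period and drop the index $t$. The algorithm holds positive probability weights $w_i$ on $Q$ for $i=1,\dots,N$, computed from earlier periods. Its estimate $\hat\beta_i\in Q$ is a median of $w_i$. On seeing $x$, it forms

$$
V(h)=\sum_{i=1}^NV_i(h),\qquad V_i(h)=\sum_{q\in Q}w_i(q)\,\phi\Big(\frac{x_i(q-\hat\beta_i)}h\Big)^2 .
$$

The function $V$ is continuous, nonincreasing, and tends to zero. Put $h_0=4\nu/\gamma$, and let $h$ be the first of $h_0,2h_0,4h_0,\dots$ with $V(h)\le\theta$. Define

$$
\mu_i=\sum_qw_i(q)\,\phi\Big(\frac{x_i(q-\hat\beta_i)}h\Big),\qquad
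f_i(q)=\phi\Big(\frac{x_i(q-\hat\beta_i)}h\Big)-\mu_i,\qquad
v_i=\sum_qw_i(q)f_i(q)^2 .
$$

The forecast and the scaled residual are

$$
\hat y=x'\hat\beta+h\sum_i\mu_i,\qquad R=\frac{y-\hat y}{h}. \tag{3}
$$

Three properties follow from the construction.

1. We have $|f_i(q)|\le2$ and $\sum_qw_i(q)f_i(q)=0$.
2. Each side of a median has weight at most $1/2$. By Cauchy–Schwarz, the positive and negative parts of the sum defining $\mu_i$ are each at most $(V_i(h)/2)^{1/2}$. Thus $\mu_i^2\le V_i(h)/2$, which gives $\|\mu\|^2\le\theta$ and $V(h)/2\le\sum_iv_i\le\theta$.
3. If $h>h_0$, then $\theta<V(h/2)\le4V(h)$, so $\sum_iv_i\ge\theta/8$.

The analysis concerns the values at the true coefficients:

$$
f_i=f_i(\beta_{0i}),\qquad F=\sum_if_i,\qquad \kappa=\sum_if_i^2 .
$$

These depend on the multipliers nonlinearly, through both $\phi$ and $h$. We therefore compare them with quantities built from the unperturbed row.

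Let $\bar V$ be $V$ with $b_i$ in place of $x_i$, and let $\bar h=\min\{a\ge4\bar\nu/\gamma:\bar V(a)\le\theta\}$. For $i\ge1$ put

$$
U_i(q)=\frac{b_i(q-\hat\beta_i)}{\bar h},\qquad u_i=U_i(\beta_{0i}),\qquad \bar\mu_i=\sum_qw_i(q)\phi(U_i(q)),
$$

$$
\bar f_i=\phi(u_i)-\bar\mu_i,\qquad d_i=u_i-\bar\mu_i .
$$

Also put

$$
d_0=b_0/\bar h,\qquad \bar\kappa=\sum_{i\ge1}\bar f_i^2,\qquad W=\max_{0\le i\le N}|d_i|,\qquad J=\{i\ge1:|u_i|>1/2\}.
$$

All of these are $\mathcal F_{t-1}$-measurable, and $|\bar\mu_i|\le\sqrt\theta$. Conditionally on the past,

$$
S=\sum_{i=0}^N\xi_id_i,\qquad \bar F=\sum_{i=1}^N\xi_i\bar f_i
$$

are therefore sums of independent terms.

**Lemma 1.** *Let $\tau=\bar h/h$. For every realization of the period:*

*a) $1/4\le\tau\le1$ and $|R-\tau S|\le\gamma/2$.*

*b) $|J|\le16\bar\kappa$, $\ \bar\kappa\le\|d\|^2$, and $\ \sqrt{\bar\kappa}/32-8\theta\le\sqrt\kappa\le8\sqrt{\bar\kappa}+8\theta$.*

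*c) $|F-\tau\bar F|\le32\bar\kappa+8\theta$ and $|S-\bar F|\le32(\bar\kappa+1)W$.*

*d) If $J=\emptyset$, then $x_i(\beta_{0i}-\hat\beta_i)/h=f_i+\mu_i$ for all $i$. If also $b_0=0$, then $|F-R|\le\gamma/4$.*

*Proof.* a) Since $|b_i|\le|x_i|\le2|b_i|$, we have $\bar V(a)\le V(a)\le\bar V(a/2)$ for all $a>0$. The first inequality and $h\ge4\bar\nu/\gamma$ give $h\ge\bar h$. The second gives $V(2\bar h)\le\theta$. As $2\bar h\ge h_0$, the doubling stops at some $h\le4\bar h$.

Put $\omega_i=\tau\xi_i$. Then $1/4\le|\omega_i|\le2$ and $x_i(q-\hat\beta_i)/h=\omega_iU_i(q)$. For any real $U$,

$$
|\phi(\omega_iU)-\omega_i\phi(U)|\le2\cdot\mathbf 1\{|U|>1/2\}\le8\phi(U)^2 . \tag{4}
$$

Hence $r_i=\mu_i-\omega_i\bar\mu_i$ satisfies $\sum_i|r_i|\le8\bar V(\bar h)\le8\theta$. By (1) and (3),

$$
R=\sum_{i\ge1}(\omega_iu_i-\mu_i)+\omega_0d_0+\frac zh=\tau S-\sum_{i\ge1}r_i+\frac zh. \tag{5}
$$

Both $8\theta$ and $|z|/h$ are at most $\gamma/4$.

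b) We have $\bar f_i=\phi(u_i)-\phi(\bar\mu_i)$, so $|\bar f_i|\le|d_i|$. Recall that $|\mu_i|,|\bar\mu_i|\le1/16$. For $i\in J$ this gives $1/4\le|\bar f_i|\le2$ and $1/16\le|f_i|\le2$. Thus $|J|\le16\bar\kappa$, and $|f_i|/|\bar f_i|\in[1/32,8]$ on $J$. For $i\notin J$ we have $f_i+r_i=\omega_i\bar f_i$. The bounds on $\sqrt\kappa$ follow from the triangle inequality and $\|r\|\le8\theta$.

c) By (4), $|F-\tau\bar F|\le2|J|+\sum_i|r_i|$. Next,

$$
S-\bar F=\xi_0d_0+\sum_{i\in J}\xi_i\big(u_i-\phi(u_i)\big),
$$

and $|u_i-\phi(u_i)|=(|u_i|-1)\vee0\le|d_i|$. So $|S-\bar F|\le2(|J|+1)W$. Now apply b).

d) If $J=\emptyset$, then $|\omega_iu_i|\le1$ for all $i$, so $f_i=\omega_iu_i-\mu_i$. The second claim follows from (5). ∎

## 3 Multiplicative Weights

The initial weights are $w_i(0)=1-s/(2N)$, with the remaining mass spread evenly over $Q\setminus\{0\}$. After $y$ is observed, the new weights are

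$$
w_i^+(q)=w_i(q)\,\frac{1+\psi f_i(q)+\chi f_i(q)^2}{1+\chi v_i},\qquad
(\psi,\chi)=\begin{cases}\big(\frac{\theta}{8R},\frac1{32}\big)&\text{if }|R|>\gamma,\\[2pt](0,-\eta)&\text{if }|R|\le\gamma,\ h>h_0,\\[2pt](0,0)&\text{if }|R|\le\gamma,\ h=h_0.\end{cases} \tag{6}
$$

By (2), $|\psi|\le1/16$, so every numerator lies in $[3/4,5/4]$. By property 1, $w_i^+$ is again a probability vector. A large residual shifts and widens the distributions, while a small residual narrows them.

Progress is measured by the potential

$$
\Phi=\sum_{i=1}^N\log\frac1{w_i(\beta_{0i})}\ge0 .
$$

Put $D=s\log(eNK/s)$. The initial potential is at most $s\log(2NK/s)+s\le2D$. Let $G$ denote the decrease in $\Phi$ during the period.

**Lemma 2.** *In the three cases of (6), respectively,*

$$
G\ge\theta\Big(\frac F{8R}-\frac1{32}\Big)+\frac\kappa{64},\qquad G\ge\eta\Big(\frac\theta8-2\kappa\Big),\qquad G=0 .
$$

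*Proof.* We have

$$
G=\sum_i\log(1+\psi f_i+\chi f_i^2)-\sum_i\log(1+\chi v_i).
$$

In the first case, apply $\log(1+a)\ge a-a^2$, valid for $|a|\le1/2$, to $a=\psi f_i+f_i^2/32$. Since $|\psi|\le1/16$ and $|f_i|\le2$,

$$
a^2\le2\psi^2f_i^2+2f_i^4/32^2\le f_i^2/64.
$$

The first sum is therefore at least $\psi F+\kappa/64$. The second is at most $\theta/32$ by property 2.

In the second case, use $\log(1-\eta f_i^2)\ge-2\eta f_i^2$, $\ -\log(1-\eta v_i)\ge\eta v_i$, and property 3. In the third case the weights do not change. ∎

**Remark 1.** The algorithm is unaffected if $(x_t,y_t,\nu_t)$ is multiplied by a positive number. Moreover, no entry of $x_t$ can change a weight by more than a constant factor. This is why no bound on the regressors is needed.

## 4 Drift Condition

Throughout this section, probabilities and expectations are conditional on $\mathcal F_{t-1}$. Let $\mathcal E=\{|R|>\gamma\}$. The first step is to show that errors in different coefficients cannot cancel reliably.

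**Lemma 3.** *If $\bar\kappa>2^{-14}\theta$, then $P(\mathcal E)\ge1/13$.*

*Proof.* We claim that $P(|S|\ge\sigma\|d\|/6)\ge1/13$.

Under Assumption 1 a), $ES^2\ge\|d\|^2$ and $E\xi_i^4\le4(E\xi_i^2)^2$, so $ES^4\le7(ES^2)^2$. The Paley–Zygmund inequality gives $P(S^2\ge ES^2/4)\ge9/112>1/13$.

Under b) or c) we use Theorem 1.2 of Rudelson and Vershynin (2015): if independent real random variables have densities bounded by $A$, then every linear combination with a unit coefficient vector has density bounded by $\sqrt2A$. It gives $P(|S|<\sigma\|d\|/6)\le\sqrt2/3$, which proves the claim.

By Lemma 1 b), $\sigma\|d\|/6>2^{-7}\sigma\sqrt\theta/6>6\gamma$. If $|S|>6\gamma$, then Lemma 1 a) gives $|R|\ge|S|/4-\gamma/2>\gamma$. ∎

The next lemma limits the harm that clipping can do to the linear term. It is proved in the Appendix. Put $\Lambda=1/\gamma$ under Assumption 1 a) or b), and $\Lambda=1/\gamma+\sigma^{-1}\log(eN)$ under c).

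**Lemma 4.** *With $C$ independent of $c_0$,*

$$
\big|E[\mathbf 1_{\mathcal E}F/R]\big|\le C\Lambda(\bar\kappa+1).
$$

Let $C_0=2^{16}$. We say that a *mistake* occurs in a period unless both

$$
|y-\hat y|\le4\nu\qquad\text{and}\qquad\|x\circ(\hat\beta-\beta_0)\|\le C_0\nu/\sigma . \tag{7}
$$

**Lemma 5.** *Let $c_0$ be a sufficiently small absolute constant. If $b_0=0$, then $EG\ge c\,\theta\,P(\text{mistake})$. If $b_0\ne0$, then $EG\ge-1$.*

*Proof.* Write $Y=\theta\,\mathbf 1_{\mathcal E}\big(F/(8R)-1/32\big)$. We have $\Lambda\ge1$ and $\theta\Lambda\le2^{13}\sqrt{c_0}+c_0$. By Lemma 4 we can therefore fix $c_0$ so that

$$
EY\ge-2^{-29}(\bar\kappa+1). \tag{8}
$$

If $J=\emptyset$ and $b_0=0$, then Lemma 1 d) gives $F/R\ge3/4$ on $\mathcal E$, and hence

$$
Y\ge\frac\theta{16}\mathbf 1_{\mathcal E}. \tag{9}
$$

*Case 1: $\bar\kappa\le2^{-14}\theta$.* Lemma 1 b) and (2) give $J=\emptyset$ and $\kappa\le\theta/64$. By Lemma 2, $G\ge Y$ on $\mathcal E$, and $G\ge\eta\theta/16$ when $|R|\le\gamma$ and $h>h_0$. Thus $G\ge Y$ always, and (8) gives $EG\ge-1$.

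Suppose $b_0=0$. By (9), $G\ge\eta\theta/16$ unless $|R|\le\gamma$ and $h=h_0$. In that remaining event $G=0$ and $|y-\hat y|\le\gamma h_0=4\nu$. Moreover, by Lemma 1 d),

$$
\|x\circ(\hat\beta-\beta_0)\|\le h_0\big(\sqrt\kappa+\|\mu\|\big)\le2\sqrt\theta\,h_0=C_0\nu/\sigma .
$$

So no mistake occurs there, and $EG\ge(\eta\theta/16)P(\text{mistake})$.

*Case 2: $\bar\kappa>2^{-14}\theta$.* Now $8\theta\le\sqrt{\bar\kappa}/64$, so Lemma 1 b) gives $2^{-12}\bar\kappa\le\kappa\le81\bar\kappa$. Lemma 2 shows that

$$
G\ge Y+\mathbf 1_{\mathcal E}\,\kappa/64-2\eta\kappa .
$$

By Lemma 3,

$$
EG\ge EY+\Big(\frac{2^{-18}}{13}-162\eta\Big)\bar\kappa\ge EY+2^{-23}\bar\kappa .
$$

Together with (8), this gives $EG\ge-1$.

Suppose $b_0=0$. If $J=\emptyset$, then $EY\ge0$ by (9), so $EG\ge2^{-37}\theta$. If $J\ne\emptyset$, then $\bar\kappa\ge1/16$ and $\bar\kappa+1\le17\bar\kappa$. In that case (8) yields $EG\ge2^{-24}\bar\kappa\ge2^{-28}\ge\theta$. ∎

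**Remark 2.** Lemma 5 holds for every row $b$ and every state of the weights. It takes the place of a restricted eigenvalue condition. Since it involves one row at a time, the rows may be chosen adaptively.

## 5 Main Results

**Theorem 1.** *Under Assumptions 1 and 2, for every $T$, the expected number of periods $t\le T$ in which (7) fails is at most*

$$
\frac C\theta\Big(s\log\frac{eNK}s+Ek_T\Big).
$$

*Here $1/\theta$ is of order $1$ under Assumption 1 a), of order $\sigma^{-2}$ under b), and of order $\sigma^{-2}+\sigma^{-1}\log(eN)$ under c).*

*If $Q$ is an arithmetic progression, the number of arithmetic operations is polynomial in $N$, $T$, $\log K$ and $\max_t\log(2+\|x_t\|\operatorname{diam}(Q)/\nu_t)$. On rational data, a rounded version with the same guarantee runs in polynomial time.*

*Proof.* The decrements $G_t$ are bounded, and $\sum_{t\le T}G_t\le2D$ because $\Phi\ge0$. Summing Lemma 5 over $t$ gives

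$$
c\,\theta\;E\,\#\{t\le T:\ b_{t0}=0\text{ and a mistake occurs}\}\le2D+Ek_T .
$$

The other periods contribute at most $k_T$ mistakes. The implementation is described in the Appendix. ∎

For fixed $\sigma$ in cases a) and b), the bound cannot be improved even with unlimited computation. The following theorem is proved in the Appendix.

**Theorem 2.** *Let $Q=\{0,\dots,K-1\}$, and let the multipliers be i.i.d. with any law satisfying Assumption 1. For every forecasting rule, possibly randomized, there is an instance satisfying Assumptions 1 and 2, with no gross errors, on which the expected number of periods with $|y_t-\hat y_t|>4\nu_t$ is at least $c\,s\log(eNK/s)$.*

We next turn to estimation with a fixed unperturbed matrix.

**Theorem 3.** *Let Assumption 1 hold with deterministic $b_{ti}$, and suppose $m_t=\min_{i\ge1}|b_{ti}|>0$. Let $\varepsilon,\delta\in(0,1)$ and let $\beta_0$ be $s$-sparse. Suppose $e_t=z_t+b_{t0}\xi_{t0}$, with $|z_t|\le c\,\sigma\varepsilon m_t$ and $k_T\le c\,\theta T$.*

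*a) Suppose $\|\beta_0\|_\infty\le1$, and $\max_{i\ge1}|b_{ti}|\le\varrho m_t$ for all $t$ and a known $\varrho$. If*

$$
T\ge\frac C\theta\,s\log\frac{eN\varrho}{\sigma\varepsilon}\,\log\frac2\delta,
$$

*then a polynomial-time estimator satisfies $\|\tilde\beta-\beta_0\|\le\varepsilon$ with probability at least $1-\delta$.*

*b) Suppose the entries of $\beta_0$ lie in a known set of $K\ge2$ consecutive integers containing $0$, and take $\varepsilon=1/3$. If $T\ge C\theta^{-1}s\log(eNK/s)\log(2/\delta)$, then $\beta_0$ is recovered exactly in polynomial time with probability at least $1-\delta$. No bound on the dynamic range is needed.*

*Proof.* Use the tolerance

$$
\nu_t=\frac{\sigma\varepsilon}{6C_0}\min_i|x_{ti}|,\qquad\text{with}\qquad\bar\nu_t=\frac{\sigma\varepsilon}{6C_0}\,m_t .
$$

For a), let $\Delta=\sigma\varepsilon/(24C_0s\varrho)$ and $Q=\Delta\mathbb Z\cap[-1,1]$. Round $\beta_0$ toward zero to get an $s$-sparse $\beta^*\in Q^N$. Then

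$$
\|\beta^*-\beta_0\|\le\varepsilon/6,\qquad |x_t'(\beta_0-\beta^*)|\le2s\Delta\varrho m_t=\bar\nu_t/2,
$$

and $D\le Cs\log(eN\varrho/(\sigma\varepsilon))$. For b), let $Q$ be the given set and $\beta^*=\beta_0$.

In both cases Assumption 2 holds for $\beta^*$ if $c$ is small. In a period without a mistake, (7) gives $\|\hat\beta_t-\beta^*\|\le\varepsilon/6$, and so $\|\hat\beta_t-\beta_0\|\le\varepsilon/3$.

Split the sample into $n=\lceil C\log(2/\delta)\rceil$ consecutive blocks of length $T'=\lfloor T/n\rfloor$. Restart the algorithm on each block, and keep the estimate from a uniformly chosen period of the block as its candidate.

At least $0.9n$ blocks contain at most $20c\theta T'$ gross errors. By Theorem 1, the candidate from such a block is within $\varepsilon/3$ of $\beta_0$ with probability at least $0.9$, conditionally on the earlier blocks. By the Azuma–Hoeffding inequality, with probability at least $1-\delta$, more than half of all candidates are this close.

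Let $\tilde\beta$ be any candidate that is within $2\varepsilon/3$ of more than half of the candidates. On the event just described, such a candidate exists and is within $\varepsilon$ of $\beta_0$. In b), both vectors are integral, so they coincide. ∎

The last theorem allows zero entries and any distribution of the unperturbed rows.

**Theorem 4.** *Let Assumption 1 hold and let $(x_t,y_t)$ be i.i.d. Let $\beta_0$ be $s$-sparse with $\|\beta_0\|_\infty\le1$, and let $\alpha,\varepsilon\in(0,1)$. Suppose $e_t=z_t+b_{t0}\xi_{t0}$, where $|z_t|\le\nu$ for a known $\nu>0$ and $P(b_{t0}\ne0)\le c\,\alpha\theta$. If*

$$
T\ge\frac{C}{\alpha\theta}\,s\log\frac{eN}\varepsilon,
$$

*then a polynomial-time procedure returns an estimate $\tilde\beta$ and a forecasting rule with the following property. With probability at least $1-\alpha$ over the sample, the procedure and a new observation $(x,y)$,*

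$$
|y-\hat y|\le4\big(\nu+\varepsilon\|x\|_\infty\big),\qquad
\|x\circ(\tilde\beta-\beta_0)\|\le\frac C\sigma\big(\nu+\varepsilon\|x\|_\infty\big).
$$

*Proof.* Take $Q=(\varepsilon/s)\mathbb Z\cap[-1,1]$ and round $\beta_0$ toward zero to $\beta^*$. Both $|x'(\beta_0-\beta^*)|$ and $\|x\circ(\beta_0-\beta^*)\|$ are at most $\varepsilon\|x\|_\infty$. Assumption 2 therefore holds for $\beta^*$ with $\nu_t=\nu+\varepsilon\|x_t\|_\infty$ and $\bar\nu_t=\nu+\varepsilon\max_{i\ge1}|b_{ti}|$. Also $D\le s\log(3eN/\varepsilon)$.

Return the weights held at the start of a uniformly chosen period $t\le T$, with their medians and the forecast (3). These weights are independent of $(x_t,y_t)$. The probability of a mistake on a new observation thus equals the expected fraction of mistakes in the sample. By Theorem 1, this is at most $\alpha$. ∎

**Remark 3.** With continuously distributed regressors, integer coefficients and exponentially small noise, lattice reduction can recover $\beta_0$ from very few observations (Gamarnik and Zadik, 2018). Theorem 3 b) also covers pure random signs, and it tolerates noise of order $\sigma m_t$ together with gross errors.

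## 6 Examples

### 6.1 Relative Perturbations

Let $x_{ti}=b_{ti}(1+\sigma\zeta_{ti})$, where $\sigma\le1/3$ and the $\zeta_{ti}\in[-1,1]$ are independent. Moving the factor $1-\sigma$ into $b_{ti}$ leaves the multiplier $(1+\sigma\zeta_{ti})/(1-\sigma)\in[1,2]$.

If $\zeta_{ti}$ has the triangular density, Assumption 1 b) holds. If it is uniform, c) holds, and the rate is the same once $\sigma\le1/\log(eN)$. For triangular perturbations of fixed size, and with $\varrho/\varepsilon$ polynomial in $N$, Theorem 3 needs $O(s\log N)$ observations at any fixed confidence level. This holds even when the unperturbed matrix has rank one.

### 6.2 Symmetric Regressors and Errors without Moments

Suppose the vectors $(x_t,e_t)$ are i.i.d. and their law is unchanged when any one of the $N+1$ coordinates changes sign. The magnitudes may have arbitrary tails and arbitrary dependence. Given the magnitudes, the signs are independent and fair, so Assumption 1 a) holds with $b_{ti}=|x_{ti}|$.

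For the error we use the split of Bai and Feng (2019) into a bounded part and a large part carrying a fair sign:

$$
z_t=e_t\,\mathbf 1\{|e_t|\le\nu\},\qquad b_{t0}=|e_t|\,\mathbf 1\{|e_t|>\nu\}.
$$

Theorem 4 then applies with $T=O(\alpha^{-1}s\log(eN/\varepsilon))$, for any $\nu>0$ such that $P(|e_t|>\nu)\le c\alpha$.

Similarly, Theorem 3 applies, conditionally on the magnitudes, to any matrix with independent symmetric nonzero entries. A Gaussian matrix with an arbitrary positive variance profile is one example. For standard Cauchy entries one may take $\varrho=(2NT/\delta)^2$ outside an event of probability $\delta$. At any fixed confidence level, $O(s\log(eN/\varepsilon))$ noiseless observations then suffice.

## 7 Conclusion

Independent multiplicative randomness makes sparse linear regression tractable for every underlying design. For random signs, and for smooth relative perturbations of fixed size, a polynomial-time algorithm matches the best mistake bound attainable with unlimited computation, up to a constant.

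The guarantees hold for each fixed $\beta_0$, not simultaneously for all sparse vectors. For real coefficients the sample size grows with the logarithm of the precision, and the error bounds are proportional to the noise tolerance instead of vanishing with $T$. We also do not know whether the factor $\sigma^{-2}$ is necessary for efficient algorithms, or whether the extra logarithm under Assumption 1 c) can be removed.

## Appendix

### Proof of Lemma 4

Put $H=\mathbf 1_{\mathcal E}\,\tau/R$ and $M=E\bar F$. On $\mathcal E$, Lemma 1 a) gives $|\tau S|\le\frac32|R|$. Therefore

$$
|H|\le1/\gamma,\qquad |HS|\le3/2,\qquad |H|\le\frac{2}{|S|\vee\gamma}. \tag{A1}
$$

Write

$$
\mathbf 1_{\mathcal E}\frac FR=\mathbf 1_{\mathcal E}\frac{F-\tau\bar F}R+(\bar F-M)H+MH .
$$

By Lemma 1 c), the first term is at most $(32\bar\kappa+8\theta)/\gamma$ in absolute value. By independence, $\operatorname{Var}\bar F\le4\bar\kappa$, so the second has expected absolute value at most $2\sqrt{\bar\kappa}/\gamma$. It remains to bound $|M|\,|EH|$. Under Assumption 1 a), $M=0$ and the proof is complete.

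Suppose that $|M|\ge64(\bar\kappa+1)W$. Then Lemma 1 c) gives $|S-\bar F|\le|M|/2$, so $|M|\le2|\bar F-M|+2|S|$. By (A1),

$$
|M|\,E|H|\le4\sqrt{\bar\kappa}/\gamma+3,
$$

which suffices. We may therefore assume

$$
W>0,\qquad|M|\le64(\bar\kappa+1)W. \tag{A2}
$$

Put $\ell=\sigma W$. One of the independent summands of $S$ has a coefficient of absolute value $W$. Hence $S$ has a density $p\le1/\ell$. Under b), $p$ also has Lipschitz constant $1/\ell^2$.

*Under b).* Let $H_0=S/(\gamma^2+S^2)$. We claim that

$$
|H-H_0|\le\frac{C\gamma}{\gamma^2+S^2}.
$$

For $|S|\le8\gamma$ this holds because $|H|,|H_0|\le1/\gamma$. For $|S|>8\gamma$, Lemma 1 a) shows that $\mathcal E$ occurs and that $H=1/(S+a)$ with $|a|\le2\gamma$. Both $H$ and $H_0$ are then within $3\gamma/S^2$ of $1/S$, which proves the claim.

Integrating against $p$ gives $E|H-H_0|\le C/\ell$. Since $H_0$ is odd in $S$ and $|H_0|\le1/|S|$,

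$$
|EH_0|\le\int_0^\ell\frac{|p(a)-p(-a)|}a\,da+\frac1\ell\le\frac3\ell .
$$

By (A2) and (2), $|M|\,|EH|\le C(\bar\kappa+1)/\sigma\le C(\bar\kappa+1)/\gamma$.

*Under c).* By (A1),

$$
E|H|\le\frac2\ell\int_{-\ell}^{\ell}\frac{da}{|a|\vee\gamma}+\frac2\ell\le\frac C{\sigma W}\log\Big(e+\frac W\gamma\Big).
$$

If $W\le N$, use (A2). If $W>N$, use $|M|\le4N$ and the fact that $W^{-1}\log(e+W/\gamma)$ decreases in $W$. In both cases,

$$
|M|\,E|H|\le\frac{C(\bar\kappa+1)}\sigma\Big(\log(eN)+\log\frac e\gamma\Big).
$$

Finally, $\sigma^{-1}\le\gamma^{-1/2}$ by (2), and $\log(e/\gamma)\le2\gamma^{-1/2}$. So the right side is at most $C\Lambda(\bar\kappa+1)$. ∎

### Implementation in Theorem 1

Store the weights without normalization, and treat $q=0$ separately. Each numerator in (6) is a piecewise quadratic function of $q$ with at most two breakpoints. After $t$ periods, $w_i$ is therefore piecewise polynomial, with $O(t)$ pieces of degree at most $2t$.

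A polynomial can be summed over an arithmetic progression by the power-sum formulas. This gives the normalizing constants, $V(h)$ and $\mu_i$. Bisection gives each median in $O(\log K)$ evaluations. Since $V(h)\le\|x\|^2\operatorname{diam}(Q)^2/h^2$ and $h_0\sqrt\theta\ge\nu$, the number of doublings is $O(\log(2+\|x\|\operatorname{diam}(Q)/\nu))$.

For rational data, decrease $\sigma$ to a power of two and $\theta$ to a power of four, so that $\gamma$ is rational. This changes only the constants. View each numerator in (6) as a quadratic polynomial in the clipped value, and round its three coefficients to multiples of $1/(32NT)$.

Each numerator then changes by a relative amount of at most $1/(8NT)$, so $G_t$ changes by at most $1/T$. Lemma 5 holds for arbitrary current weights, so the proof of Theorem 1 goes through with $2D+1$ in place of $2D$. Each stored factor has polynomial bit length, and so does a product of $T$ such factors. ∎

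### Proof of Theorem 2

We draw $\beta_0$ at random and bound the average number of missed forecasts. Since $K\ge2$, it suffices to prove the lower bound $cs\log K$ and, when $N/s$ exceeds an absolute constant, the lower bound $cs\log(N/s)$.

*The values.* Let $L$ be the largest integer with $\sum_{l=0}^{L-1}100^l\le K-1$. Then $L\ge c\log K$. For $i\le s$, set $\beta_{0i}=\sum_{l=0}^{L-1}a_{il}100^l$ with independent fair bits $a_{il}$, and set the other coefficients to zero.

For each $i\le s$, run through $l=L-1,\dots,0$. Take $b$ to be the $i$th unit vector, and set

$$
\nu=\frac{100^l}{40},\qquad y=x_i\sum_{j\ge l}a_{ij}100^j .
$$

Then $|z|\le2\cdot100^l/99\le\nu$. Given the earlier observations and $x$, the response takes two equally likely values that are at least $40\nu$ apart. Each of these $sL$ forecasts therefore misses with probability at least $1/2$.

*The support.* Take $s$ disjoint blocks of $n=\lfloor N/s\rfloor$ coordinates. In each block, independently place a single coefficient equal to one at a uniform location. Treat the blocks in turn.

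Let $I$ be the set of locations in the current block that are consistent with the observations so far. The true location is uniform on $I$. Let $b$ be the indicator of the first $\lfloor|I|/2\rfloor$ elements of $I$. Set $\nu=1/10$, and let $y$ be $x'\beta_0$ rounded toward zero to a multiple of $1/10$.

While $|I|\ge2$, each of the events $y=0$ and $|y|\ge1$ has conditional probability at least $1/3$. So the forecast misses with probability at least $1/3$.

The response has at most $23$ possible values, so $E(1/|I|)$ grows by a factor of at most $23$ per period. After $k$ periods, $P(|I|=1)\le23^k/n$. This is at most $1/2$ for $k\le\log(n/2)/\log23$. Each block therefore contributes at least $c\log n$ expected misses. ∎
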